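\documentclass[oneside,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\EE{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\cL{\mathcal L}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\def\cA{\mathcal A}
\def\cH{\mathcal H}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{On the spectral sets of the directed landscape}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The directed landscape is known to generate a black noise. We determine the size of its spectrum: for every square integrable functional of the landscape, almost every nonempty spectral set has Hausdorff dimension $1/3$. It follows that a directed landscape and a Brownian web carried by the same noise are always independent. In particular, their noises are not isomorphic.
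\end{abstract}

\section{Introduction and main results}

A noise is a stationary family of $\sigma$-fields $(\cF_{s,t})_{s<t}$ such that $\cF_{s,t}$ and $\cF_{t,u}$ are independent and together generate $\cF_{s,u}$. Each square integrable functional of a noise has a spectral measure, which lives on the compact subsets of the time axis. For white noise these sets are finite, and one recovers the Wiener chaos expansion. In 1998 Tsirelson and Vershik \cite{TV} constructed noises, called black, whose nonempty spectral sets are all infinite. Two natural examples were found later: the Brownian web \cite{T,EF} and the scaling limit of critical planar percolation \cite{SS}. In both cases the size of the spectrum has been computed. The spectral set of one particle of the web has dimension $1/2$ \cite{T,WW}, and Garban, Pete and Schramm \cite{GPS} found the exponent $3/4$ for the spectral sample of a percolation crossing.

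A third example comes from the KPZ universality class. The directed landscape, constructed by Dauvergne, Ortmann and Vir\'ag \cite{DOV}, is the scaling limit of the solvable models of last passage percolation. Himwich and Parekh \cite{HP} proved the following.

\begin{theorem}\label{hp}
The noise generated by the directed landscape is black. It is independent of every white noise carried by the same noise.
\end{theorem}

Ganguly, Ginsburg and Himwich \cite{GGH} then showed that the landscape is also a two-dimensional black noise; see \cite{OC} for recent concentration estimates. For the prelimiting models, Ganguly and Hammond \cite{GH} located the onset of chaos of geodesics at the noise level $n^{-1/3}$, and Ahlberg, Hillairet and Toropova \cite{AHT} established noise sensitivity of the passage time. Bhatia \cite{B} obtained a nontrivial dynamics on the landscape.

Theorem \ref{hp} does not say how large the spectral sets are, and it does not distinguish the landscape from other black noises. As far as we know, the dimension of these sets has remained open. Here we compute it, for all functionals at once.

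\subsection{Notations}
\leavevmode\par
\vspace{0.2cm}

The directed landscape is a random continuous function $\cL(x,s;y,t)$, defined for $x,y\in\RR$ and $s<t$. Its restrictions to disjoint time intervals, which we call strips, are independent, and
$$\cL(x,s;z,u)=\max_y\{\cL(x,s;y,t)+\cL(y,t;z,u)\},\qquad s<t<u.$$
Paths, their lengths and geodesics are defined as in \cite{DOV}. The value $\cL(x,s;y,t)$ is the largest length of a path from $(x,s)$ to $(y,t)$.

Let $\cF_{s,t}=\cF_{[s,t]}$ be the $\sigma$-field generated by the strip $[s,t]$. For an open set $O\subset\RR$, let $\cF_O$ be generated by the strips contained in $O$. We recall the following from \cite[Section 9]{T}.

\begin{definition}
The spectral measure of a square integrable functional $U$ of $\cL$ is the finite measure $\mu_U$ on the compact sets $S\subset\RR$ such that, for every closed set $E$,
$$\mu_U(S\cap E=\emptyset)=\EE\big[\EE[U|\cF_{E^c}]^2\big].$$
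\end{definition}

The empty set has mass $\EE[U]^2$, and $\mu_U(t\in S)=0$ for every $t$. There is a projection valued measure $\Pi$ with $\mu_U(\cdot)=\|\Pi(\cdot)U\|_2^2$. Hence the functionals which do not charge a given Borel family of compact sets form a closed subspace of $L^2$. Also, functionals with mutually singular spectral measures are orthogonal.

If $Z=\bigcup_nE_n$ is a countable union of compact sets, we put
$$\cG_Z=\bigcap_n\cF_{(E_1\cup\dots\cup E_n)^c}.$$
Conditional expectation given $\cG_Z$ is the projection $\Pi(S\cap Z=\emptyset)$.

Let $A$ be a finite union of intervals. We denote by $\cL^A$ the landscape obtained by replacing the strips of $A$ with independent copies, and by $U^A$ the functional $U$ evaluated on $\cL^A$. Then
\begin{equation}\label{res}
\EE[UU^A]=\mu_U(S\cap A=\emptyset),\qquad \EE[(U-U^A)^2]=2\mu_U(S\cap A\neq\emptyset).
\end{equation}

Brownian motions are two-sided and have variance $2$ unless otherwise stated. The letters $c,C$ stand for positive constants which may change from line to line.

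\subsection{Main results}
\leavevmode\par
\vspace{0.2cm}

\begin{theorem}\label{main}
Let $U$ be a square integrable functional of the directed landscape. Then $\mu_U$-almost every nonempty set $S$ satisfies the following.
\begin{itemize}
\item[(i)] $S$ has finite $\frac13$-dimensional Hausdorff measure.
\item[(ii)] $S$ has Hausdorff dimension exactly $\frac13$.
\end{itemize}
\end{theorem}

The difficult point is that the lower bound in (ii) holds almost everywhere, and not only with positive mass. It rules out any nontrivial part of the landscape with a thinner spectrum.

Theorem \ref{main} shows that the landscape is independent of every noise which is carried by a common noise with it and whose spectral measures do not charge the sets of dimension $1/3$. This contains Theorem \ref{hp}. It also has the following consequence, where $X_{s,t}(x)$ denotes the position at time $t$ of the path of the Brownian web started from $(x,s)$.

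\begin{corollary}\label{web}
Suppose that a directed landscape $\cL$ and a Brownian web $X$ are carried by one noise $(\mathcal N_{s,t})$, in the sense that $\cL(x,s;y,t)$ and $X_{s,t}(x)$ are always $\mathcal N_{s,t}$-measurable. Then $\cL$ and $X$ are independent. In particular, the noises generated by $\cL$ and by $X$ are not isomorphic.
\end{corollary}

Let us deduce the corollary. A functional of $\cL$, or of $X$, has the same spectral measure in its own noise and in $(\mathcal N_{s,t})$. By \cite{T,WW}, the spectral set of $X_{0,1}(0)$ is distributed as $\{\tau-t:0\le t\le\tau,\ \beta_t=0\}$, where $\tau$ is uniform on $[0,1]$ and $\beta$ is an independent Brownian motion. This set has dimension $1/2$. By Theorem \ref{main}, every increment $X_{s,t}(x)-x$ is therefore orthogonal to every functional of $\cL$.

Take a square integrable functional $V$ of $\cL$ and set $N_t=\EE[V|\mathcal N_{-\infty,t}]$. Let $X^1,\dots,X^n$ be paths of the web. Conditionally on $\mathcal N_{-\infty,s}$, the variable $X^i_t-X^i_s$ is an increment as above, and $N_t$ is a functional of the strip $[s,t]$. Thus $\langle X^i,N\rangle=0$. Every square integrable functional of finitely many coalescing Brownian paths is a constant plus a sum of stochastic integrals with respect to these paths. It is therefore uncorrelated with $V$, and the corollary follows.

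\vspace{0.2cm}
We now describe the proof of Theorem \ref{main}. In Sections \ref{strip} and \ref{near} we show that resampling a strip of height $r$ changes a passage time by an amount of order $r^{1/3}$. This gives (i). As in \cite{HP}, the estimates rest on the near maximizers of Brownian profiles.

In Section \ref{cantor} we prove that Cantor sets $E$ of dimension larger than $2/3$ are hit with positive spectral mass. The reason is that two small and well separated perturbations of the landscape have, with high probability, exactly additive effects. This is a form of the stability of geodesics studied in \cite{GH}.

It remains to pass from positive mass to full mass. We put a copy of $E$ in every dyadic interval and call $Z$ the union of these copies. Following an idea of \cite{GPS}, we condition $S$ to avoid a set, because this operation is a conditional expectation and so preserves positivity. Suppose that $S$ has avoided $Z$ before the small interval $I$ containing $\max S$. The mass of this event is the covariance of two passage times across $I$, whose pasts are conditionally independent and whose futures are independent. In Sections \ref{spike} and \ref{end} we show that a fixed fraction of this mass comes from sets which hit the copy of $E$ in $I$. Since this holds at every scale, no nonempty $S$ can avoid $Z$. Translating $Z$ then gives (ii).

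Section \ref{interp} restates the result as a threshold for noise sensitivity.

\section{Proofs}

\subsection{Known facts about the landscape}
\leavevmode\par
\vspace{0.2cm}

We use the following results.

\begin{itemize}
\item[(F1)] \cite{DOV} The law of $\cL$ is invariant under translations, reflection and time reversal, and under the scaling $\cL\mapsto q^{-1}\cL(q^2x,q^3s;q^2y,q^3t)$. The field $\cL(x,s;y,t)+(x-y)^2/(t-s)$ is invariant under the shears $(x,t)\mapsto(x+at,t)$. The process $\cA(x)=\cL(x,0;0,1)$ is the parabolic Airy$_2$ process. Thus $\cA(x)+x^2$ is stationary, and for $m\ge1$ the Tracy--Widom tails give
$$e^{-Cm^{3/2}}\le\PP(\cA(0)>m)\le\PP(|\cA(0)|>m)\le Ce^{-cm^{3/2}}.$$

\item[(F2)] \cite[Corollary 10.7]{DOV} For each $\beta\in[0,1/3)$ there is a variable $\zeta$, with $\PP(\zeta>m)\le Ce^{-cm^{3/2}}$, such that for all $x,y$ and $0\le s<t\le1$,
$$\Big|\cL(x,s;y,t)+\frac{(x-y)^2}{t-s}\Big|\le\zeta\,(t-s)^\beta\log^2(2+|x|+|y|).$$

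\item[(F3)] \cite{MQR,NQR} If $B$ is a Brownian motion independent of $\cL$, then
$$f_t(y)=\sup_x\{B(x)+\cL(x,0;y,t)\}$$
is a Brownian motion in $y$, up to a random additive constant.

\item[(F4)] \cite{D} The law of $(\cA(x)-\cA(0))_{|x|\le1}$ has a bounded density with respect to the law of Brownian motion.

\item[(F5)] \cite{BGH}, building on \cite{H}. The probability that two disjoint geodesics join $[-v,v]\times\{0\}$ to $[-v,v]\times\{1\}$ is at most $v^{3/2-o(1)}$ as $v\to0$. We only need the bound $Cv^{5/4}$.

\item[(F6)] \cite{GGH} For an open interval $J$, restrict the passage times to paths staying in $J$. The restricted fields corresponding to disjoint intervals are independent.

\item[(F7)] Every finite family of passage times is positively associated. This follows from Harris' inequality and the convergence of exponential last passage percolation to $\cL$ \cite{DV}.
\end{itemize}

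Call $U\in L^2$ \emph{increasing} if it is a limit in probability of nondecreasing functions of finitely many passage times.

\begin{lemma}\label{fkg}
Let $U,V$ be increasing, $E$ closed, and $Z$ a countable union of compact sets. Then $\Cov(U,V|\cF_{E^c})\ge0$ a.s., and $\Cov(\EE[U|\cG_Z],\EE[V|\cG_Z])\ge0$.
\end{lemma}

\begin{proof}
Let $A$ be a finite union of intervals. The landscape is a nondecreasing function of the strips of $A$ and of its complement. These strips are independent, and each is associated by (F7). Hence $\Cov(U,V|\cF_{A^c})\ge0$ and $\Cov(U,V^A)\ge0$. Martingale convergence gives the general case.
\end{proof}

\subsection{Crossing one strip}\label{strip}
\leavevmode\par
\vspace{0.2cm}

In this paragraph $f$ and $g$ are deterministic continuous functions, and $\sigma=f+g$ attains its maximum $\sigma^*$. We consider
$$W=W(f,g)=\sup_{x,y}\{f(x)+\cL(x,0;y,1)+g(y)\}.$$
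For $j\in\ZZ$, define the gap $\Delta_j=\sigma^*-\sigma(j)$ and
$$O_j=1\vee\sup_x\frac{\max\{f(x)-f(j),\,g(x)-g(j)\}}{1+|x-j|},$$
$$G_j=(\Delta_j-5O_j^2)_+,\qquad w_j=O_j^8e^{-G_j/6}.$$
We assume that the $O_j$ and $\sum_jw_j$ are finite. Primed symbols refer to a second pair $(f',g')$, with the same landscape.

\begin{lemma}\label{cov}
There is a universal constant $C$ such that
\begin{itemize}
\item[(i)] $\EE|W-\sigma^*|^4\le C(1+\sum_jw_j)$;
\item[(ii)] $\Cov(W,W')\le C\sum_{j,j'}w_jw'_{j'}(1+|j-j'|)^{-2}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $X_j$ be the supremum defining $W$, restricted to $x\in[j,j+1]$. For such $x$ we have $f(x)+g(y)\le\sigma(j)+O_j(4+|x-y|)$. Therefore
\begin{equation}\label{Xj}
X_j\le\sigma^*-\Delta_j+5O_j^2+\xi_j,\qquad \xi_j=\sup_{x\in[j,j+1],\,y}\{\cL(x,0;y,1)+\tfrac12(x-y)^2\},
\end{equation}
and $\PP(\xi_j>m)\le Ce^{-m}$ by (F2). If $x_0$ maximizes $\sigma$, we also have
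\begin{equation}\label{low}
W\ge\sigma^*+\cL(x_0,0;x_0,1).
\end{equation}
Since $W=\sup_jX_j$, these two bounds give (i).

For $p,p'\in\RR$, put
$$c(p,p')=\Cov(1_{\{W>\sigma^*+p\}},1_{\{W'>\sigma'^*+p'\}}),$$
and define $c_{jj'}(p,p')$ in the same way with $X_j,X'_{j'}$ in place of $W,W'$. Hoeffding's formula says that $\Cov(W,W')=\iint c(p,p')\,dp\,dp'$.

For finitely many increasing events $A_j$, the variable $\sum_j1_{A_j}-1_{\cup_jA_j}$ is increasing. As in \cite{N}, association then yields $0\le c\le\sum_{j,j'}c_{jj'}$, with nonnegative terms. By \eqref{low}, we also have $c\le Ce^{-(p_-+p'_-)/2}$. Taking the geometric mean,
\begin{equation}\label{gm}
c\le Ce^{-(p_-+p'_-)/4}\sum_{j,j'}c_{jj'}^{1/2}.
\end{equation}

We have three bounds on $c_{jj'}$. By \eqref{Xj}, it is at most $\min(1,Ce^{-p-\Delta_j+5O_j^2})$, and the primed analogue holds as well. The third bound is $c_{jj'}\le Ce^{-n}$, valid when $n=|j-j'|\ge C_0(O_j+O'_{j'})$ with $C_0$ large.

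To see this, consider a path which starts from $x\in[j,j+1]$, reaches a point $z$ with $|z-j|=n/2$ and ends at $y$. Put $D=|z-x|+|y-z|\ge n/3$. If the constant $\zeta$ of (F2), centered at $j$, is at most $n$, the total weight of this path is at most
$$\sigma(j)+O_j(4+D)-D^2+2n\log^2(2D+4)<\sigma(j)-n\le X_j.$$
So, outside an event of probability $Ce^{-n}$, the variable $X_j$ is determined by the paths staying in $(j-n/2,j+n/2)$. The same holds for $X'_{j'}$, and (F6) gives the third bound.

We estimate $c_{jj'}^{1/2}$ by the product of the three bounds, each raised to the power $1/6$. The third factor is at most $CO_j^2O'^2_{j'}(1+n)^{-2}$ for all $n$. Moreover
$$\int e^{-p_-/4}\min(1,e^{-p-\Delta_j+5O_j^2})^{1/6}\,dp\le CO_j^2e^{-G_j/6}.$$
Integrating \eqref{gm} proves (ii).
\end{proof}

The next definition describes the sites near which the optimal path can be forced to pass.

\begin{definition}
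Let $K\ge1$. The integer $j$ is $K$-good for $(f,g)$ if $O_j\le K$ and
\begin{equation}\label{env}
f(x)+g(y)-\sigma(j)\le K-|x-j|^{1/10}+\tfrac1{10}(x-y)^2\qquad\text{for all }x,y.
\end{equation}
\end{definition}

If $j$ and $j'$ are both $K$-good for $(f,g)$, then \eqref{env} gives $|j-j'|\le K^{10}$.

\subsection{Near maximizers of Brownian profiles}\label{near}
\leavevmode\par
\vspace{0.2cm}

Now let $f$ be a Brownian motion, and let $g(x)=\sqrt T\cA(x/T)$ be independent of $f$. For a function $Y$ of $(f,g)$, put $\|Y\|_*=\|\EE[Y|f]\|_2$.

\begin{lemma}\label{brown}
For all large $T$,
\begin{itemize}
\item[(i)] $\sum_j\EE[w_j]\le C$;
\item[(ii)] $\sum_j\|w_j\|_*^2\le CT^{-1/2}$.
\end{itemize}
Moreover,
\begin{itemize}
\item[(iii)] $\displaystyle\lim_{K\to\infty}\limsup_{T\to\infty}\ T^{1/2}\sum_j\|w_j1_{\{j\text{ is not $K$-good}\}}\|_*^2=0$.
\end{itemize}
\end{lemma}

\begin{proof}
A quantity is called negligible if it is $O(T^{-n})$ for every $n$. Let $g_1=g$ and let $g_2$ be an independent copy. Then $\|1_A\|_*^2$ is the probability that $(f,g_1)$ and $(f,g_2)$ both belong to $A$. We write $\Delta_j^{(l)}$ for the gap of $(f,g_l)$.

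\emph{Step 1: crude bounds.} Put $a=j/T$ and $\nu=2a/\sqrt T$. By (F1),
\begin{equation}\label{drift}
(g(j+x)-g(j))_{x\in\RR}\ \overset{\text{law}}{=}\ (g(x)-g(0)-\nu x)_{x\in\RR}.
\end{equation}
So $O_j$ is at most $|\nu|$ plus a variable distributed as $O_0$. Using (F4) for $|x|\le T$ and (F2) for $|x|>T$, we find
\begin{equation}\label{tail}
\PP(O_0>\lambda)\le Ce^{-c\lambda^2}+Ce^{-c(\lambda\sqrt T)^{3/4}},\qquad\lambda\ge1.
\end{equation}
For the same reasons, the part $|x|>\sqrt T$ of the supremum defining $O_0$ exceeds $1$ with negligible probability.

Let $\mathcal J=\{j:|j|\le T\log T\}$. For $j\notin\mathcal J$, let $\mathcal E_j$ be the event that
$$\sigma(0)-\sigma(j)<\tfrac12\sqrt Ta^2\quad\text{or}\quad O_j>T^{1/8}|a|.$$
The first condition has probability at most $Ce^{-c|a|^3}$ by (F1), and the second is controlled by \eqref{tail}. Hence $\sum_{j\notin\mathcal J}|j|^n\PP(\mathcal E_j)^{1/2}$ is negligible for every $n$. Outside $\mathcal E_j$ we have $G_j\ge\sqrt Ta^2/4$.

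It follows that the indices $j\notin\mathcal J$ make a negligible contribution to the three sums. For $j\in\mathcal J$, so do the events $\{O_j>\log T\}$ and $\{G_j>\log^2T\}$. From now on $j\in\mathcal J$, and so $|\nu|\le1$.

\emph{Step 2: a wedge.} By (F4) and \eqref{drift}, at the cost of a constant factor in all probabilities, we may assume that the increments of $g_1,g_2$ on $[j-T,j+T]$ are those of independent Brownian motions with drift $-\nu$. The two sides of $j$ are then independent.

Fix $m\in\{1,2\}$ and one side of $j$. Let $Y=(Y_l)_{l\le m}$ be the increments of the functions $f+g_l$ on this side, with the drift removed. For $m=2$, the coordinates of $Y$ have correlation $1/2$. In orthonormal coordinates, the region $\{Y_1<k,Y_2<k\}$ is thus a wedge of angle $2\pi/3$. Put $\alpha=1$ if $m=1$ and $\alpha=3/2$ if $m=2$. For $k,R\ge1$ and fixed $A$,
\begin{equation}\label{wedge}
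\EE\Big[\exp\Big(\frac A{\sqrt R}\sup_{[0,R]}|Y|\Big);\ \max_l\sup_{[0,R]}Y_l\le k\Big]\le C\Big(\frac k{\sqrt R}\Big)^\alpha.
\end{equation}
Indeed, the probability of staying in the wedge or half-line up to time $R$ is at most $C(k/\sqrt R)^\alpha$ \cite{S}. The probability of travelling a distance $\sqrt R$ inside it obeys the same bound. After such a passage, the strong Markov property gives a Gaussian tail for $\sup|Y|/\sqrt R$.

For $T/16\le R\le T$, let $p(k)$ be the probability that the $m$ processes, now with their drift, stay below $k$ on $[0,R]$. We apply the Cameron--Martin formula and \eqref{wedge} on the shorter interval $[0,R/(1+|a|)^2]$, and obtain
\begin{equation}\label{p1}
p(k)\le C(1+|a|)^\alpha k^\alpha T^{-\alpha/2}.
\end{equation}
On the side where the drift points towards the barrier, we have the better bound
\begin{equation}\label{p2}
p(k)\le C(1+|a|)^{-6}k^{\alpha+6}T^{-\alpha/2}.
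\end{equation}
In fact, on this side $Y$ itself must stay below $k$. If $k>|\nu|R/2$, then $1+|a|\le Ck$ and \eqref{wedge} is enough. Otherwise $|Y_1(R)|\ge|\nu|R/2\ge c|a|\sqrt R$, and \eqref{wedge} gives an extra factor $e^{-c|a|}$.

\emph{Step 3: proof of (i) and (ii).} We claim that, for $i,j\in\mathcal J$, $k\ge1$ and $\lambda\ge0$, up to a negligible error,
\begin{equation}\label{key}
\PP\big(\max_{l\le m}\Delta_j^{(l)}\le k,\ O_i>\lambda\big)\le C(k+|i-j|)^Ce^{-c\lambda^2}\,\frac{T^{-\alpha}}{(1+|a|)^4}.
\end{equation}
For $\lambda\le8$ this is the product of \eqref{p1} and \eqref{p2}. For $|i-j|>\sqrt T$ it follows from \eqref{tail}.

In the remaining case, outside a negligible event, there is a dyadic number $R\in[1,2\sqrt T]$ such that $f$ or $g$ varies by at least $\lambda R/2$ on $[i-R,i+R]$. For a given $R$, this has probability at most $Ce^{-c\lambda^2R}$. We condition on all increments within distance $|i-j|+R$ of $j$. Beyond this distance we apply \eqref{p1} and \eqref{p2}, with $k$ increased by the displacement already made. The Cauchy--Schwarz inequality and a summation over $R$ give \eqref{key}.

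Now we write
\begin{equation}\label{dec}
w_j\le C\sum_{k,\lambda\ge1}\lambda^8e^{-k/6}\,1_{\{\Delta_j\le k+5\lambda^2,\ \lambda-1<O_j\le\lambda\}}.
\end{equation}
By Step 1, only $k,\lambda\le1+\log^2T$ matter. Also $\sum_j(1+|j|/T)^{-4}\le CT$. Thus \eqref{key} with $i=j$ gives (i) for $m=1$. Together with Minkowski's inequality, it gives (ii) for $m=2$.

\emph{Step 4: proof of (iii).} The bounds of Step 3 are summable in $k$, $\lambda$ and $a$. So we may fix $k$, suppose that $|a|$ is bounded, and let constants depend on these bounds. It suffices to show that
\begin{equation}\label{goal}
\PP\big(\Delta_j^{(1)}\le k,\ \Delta_j^{(2)}\le k,\ \eqref{env}\text{ fails}\big)\le\epsilon_KT^{-3/2}
\end{equation}
up to a negligible error, with $\epsilon_K\to0$.

For $x\in[i,i+1]$ we have $f(x)+g(y)\le\sigma(i)+7O_i^2+(x-y)^2/10$. If \eqref{env} fails, there is therefore an integer $i$ such that, with $n=|i-j|$,
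$$\sigma(i)-\sigma(j)+7O_i^2>K-1-n^{1/10}.$$
Since $\sigma(j)\ge\sigma(0)-k$, an index $i\notin\mathcal J$ can only satisfy this on $\mathcal E_i$. By \eqref{key}, the indices $i\in\mathcal J$ with $7O_i^2>K/2+n^{1/10}$ contribute at most $\epsilon_KT^{-3/2}$.

Any other index satisfies $K/2-1-2n^{1/10}<\sigma(i)-\sigma(j)\le k$. Consequently, for one side of $j$ and some dyadic $R\ge R_K$, where $R_K\to\infty$, the following event $N_R$ occurs: the maximum of $\sigma-\sigma(j)$ over the points of this side at distance between $R$ and $2R$ from $j$ belongs to $[-CR^{1/10},k]$.

The increment of $f$ between the distances $R/2$ and $R$ has a density bounded by $CR^{-1/2}$. So $N_R$ has probability at most $CR^{-2/5}$, conditionally on $g_1,g_2$ and on the increments of $f$ on the other side and up to distance $R/2$.

If $R>T/8$, we use \eqref{p1} on both sides up to distance $T/16$. The contribution of $N_R$ to \eqref{goal} is then at most $CR^{-2/5}T^{-3/2}$.

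If $R\le T/8$, we work with the Brownian law of Step 2. We use \eqref{p1} on the other side, and also beyond distance $2R$ on this side. Then we apply the Cauchy--Schwarz inequality conditionally on the increments up to distance $R/2$. The contribution is at most
$$CT^{-3/2}R^{-1/5}\,\EE\big[(k+|Y(R/2)|+\sqrt R)^{3/2};\ \text{survival up to }R/2\big].$$
The expectation is bounded, by \eqref{wedge} and the Cameron--Martin formula, because $|\nu|\sqrt R\le C$. Summing over dyadic $R\ge R_K$ proves \eqref{goal}.
\end{proof}

We apply these estimates to the passage time from Brownian initial data,
$$H=H(B)=\sup_x\{B(x)+\cL(x,0;0,1)\}.$$
The Brownian motion $B$ is never resampled, and $\mu_H$ denotes the average of $\mu_{H(B)}$ over $B$.

Fix $\kappa>0$ and an interval $I=[t,t+r]\subset[0,1-\kappa]$. Rescale the strip $I$ to $[0,1]$. Then
\begin{equation}\label{scale}
H=r^{1/3}W(f,g),\quad f(x)=r^{-1/3}f_t(r^{2/3}x),\quad g(y)=r^{-1/3}\cL(r^{2/3}y,t+r;0,1).
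\end{equation}
The profiles $f$ and $g$ are independent of each other and of the strip. By (F1) and (F3), up to an additive constant, they are as in Lemma \ref{brown}, with $T=((1-t-r)/r)^{2/3}$. Note that $\kappa^{2/3}r^{-2/3}\le T\le r^{-2/3}$.

\begin{lemma}\label{infl}
For small $r$, with constants depending only on $\kappa$,
$$cr^{1/3}\le\|H-H^I\|_2\le\|H-H^I\|_4\le Cr^{1/3}.$$
\end{lemma}

\begin{proof}
Lemmas \ref{cov}(i) and \ref{brown}(i) give $\EE|W-\sigma^*|^4\le C$, and the upper bound follows. They also give a constant $K$ such that $\EE[W-\sigma^*|f,g]\le K$ with probability at least $1/2$. On this event, \eqref{low} yields $\Var(W|f,g)\ge\PP(\cA(0)>K+1)>0$.
\end{proof}

We shall return to point-to-point passage times as follows. For $\eta>0$, the event
\begin{equation}\label{peak}
\{B(x)\le\eta\text{ for }|x|\le\eta,\quad B(x)\le|x|-1/\eta\text{ for }|x|\ge\eta\}
\end{equation}
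has positive probability. By (F2) and continuity, $H(B)\to\cL(0,0;0,1)$ in $L^2$ as $\eta\to0$, uniformly over $B$ in this event.

\subsection{Cantor sets which meet the spectrum}\label{cantor}
\leavevmode\par
\vspace{0.2cm}

Fix $d\in(2/3,1)$ and put $\lambda=2^{-1/d}$. Let $E\subset[1/3,2/3]$ be the symmetric Cantor set whose $n$-th stage $E_n$ consists of $2^n$ intervals of length $\lambda^n/3$. Its Hausdorff and box dimensions are equal to $d$. Constants may now depend on $d$.

\begin{lemma}\label{add}
Let $I=[s-\varepsilon,s]\subset[1/3,2/3]$, and let $A\subset[s+u,2/3]$ be a finite union of intervals $I'$. Assume that $\varepsilon^{2/3}+\sum_{I'}|I'|^{2/3}\le C_1u^d$. Then, for small $u$,
$$\PP(H+H^{I\cup A}\ne H^I+H^A)\le Cu^c,$$
where $C$ may depend on $C_1$. Here all four landscapes use the same replacement strips.
\end{lemma}

\begin{proof}
The four landscapes agree on the strip $[s,s+u]$. Let $\pi$ and $\pi'$ be optimal paths for $H$ and $H^{I\cup A}$. If they meet during $[s,s+u]$, exchanging their final parts shows that $H+H^{I\cup A}\le H^I+H^A$. The pair $(\cL^I,\cL^A)$ has the same law as $(\cL,\cL^{I\cup A})$, and gives the opposite inequality in the same way. It is thus enough to bound the probability that $\pi$ and $\pi'$ are disjoint on $[s,s+u]$.

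Set
$$e=d-\tfrac23,\qquad\delta=\frac e{100},\qquad\rho=u^{2/3+e/3},\qquad\theta=u^{e/6}.$$
Choose an integer $m\ge48/e$, and put $h=u/m$ and $t_k=s+kh$ for $0\le k\le m$. Choose $\beta$ in (F2) close enough to $1/3$ that $\varepsilon^\beta\le Cu^{d/2-\delta}$ and $h^\beta\le Ch^{1/3}u^{-\delta}$.

Outside an event of probability $O(u)$, the following hold:
\begin{itemize}
\item the constants $\zeta$ of the four landscapes are at most $u^{-\delta}$;
\item $|B(x)|\le u^{-\delta}(1+|x|)$ for all $x$;
\item $|f_{t_k}(x)-f_{t_k}(y)|\le u^{-\delta}(|x-y|+u)^{1/2}$ for all $k$ and $|x|,|y|\le1/u$.
\end{itemize}
Call this the regular event. On it, every path whose weight is within $2$ of the optimum, in any of the four landscapes, stays in $[-1/u,1/u]$.

\emph{Step 1: the paths are close at the times $t_k$.} We recover the position of the maximum from a perturbation of its value, as in \cite{P}. Fix $k$. Let $f,f'$ be the past profiles at time $t_k$ in $\cL$ and $\cL^{I\cup A}$, and let $g,g'$ be the future profiles. Write $M(\phi,\chi)=\max(\phi+\chi)$. The points $X=\pi(t_k)$ and $X'=\pi'(t_k)$ maximize $f+g$ and $f'+g'$ respectively.

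Take a grid of mesh $\rho$ with an independent uniform shift. On the cells which meet $[-1/u,1/u]$, let $b$ be $f$ minus its linear interpolation, and let $b=0$ elsewhere. Given the grid, let $\psi$ be an independent copy of $b$. Then $\EE\|b\|_\infty\le C\sqrt{\rho\log(1/u)}$, and
$$f_\theta=f+(\cos\theta-1)b+\psi\sin\theta$$
is again a Brownian motion. We add the condition $\|\psi\|_\infty\le1$ to the regular event.

Put $\tilde\psi=\psi\sin\theta$. The variable
$$D=M(f+\tilde\psi,g)-M(f,g)-\tilde\psi(X)$$
is nonnegative. We have $\EE[\psi(X)]=0$ and $\EE[M(f_\theta,g)-M(f,g)]=0$, so that $\EE[D]\le\theta^2\EE\|b\|_\infty$. The same bound holds for the variable $D'$ defined from $(f',g',X')$. Now
\begin{align*}
\tilde\psi(X)-\tilde\psi(X')={}&\big[M(f+\tilde\psi,g)-M(f+\tilde\psi,g')\big]+\big[M(f+\tilde\psi,g')-M(f'+\tilde\psi,g')\big]\\
&-(H-H^{I\cup A})-D+D'.
\end{align*}

By \eqref{res} and Lemma \ref{infl}, $H-H^A$ and $H-H^{I\cup A}$ have $L^2$ norm at most $Cu^{d/2}$. The first bracket is within $2\theta^2\|b\|_\infty$ of $M(f_\theta,g)-M(f_\theta,g')$, which has the law of $H-H^A$. The second bracket compares two optimization problems which differ only in the strip $I$. On the regular event, (F2) bounds it by $Cu^{-\delta}\varepsilon^\beta\log^2(1/u)$.

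Both $u^{d/2}$ and $\theta^2\sqrt\rho$ are equal to $\theta\sqrt\rho\,u^{e/6}$. We conclude that
$$\EE\big[|\psi(X)-\psi(X')|;\ \text{regular event}\big]\le C\sqrt\rho\,u^{e/8}.$$

Suppose that $|X|\le1/u$ and $|X-X'|>\rho$. Given $X$, $X'$ and the grid, the variables $\psi(X)$ and $\psi(X')$ are then independent. The first is Gaussian with variance $2\rho V(1-V)$, where $V$ is the relative position of $X$ in its cell. Given $X$ and $X'$, the variable $V$ is uniform on $[0,1]$. So $|\psi(X)-\psi(X')|\le\sqrt\rho\,u^{e/16}$ has conditional probability at most $Cu^{e/16}$. Together with Markov's inequality, this gives
\begin{equation}\label{close}
\PP(|\pi(t_k)-\pi'(t_k)|>\rho)\le Cu^{e/16}.
\end{equation}

\emph{Step 2: close paths meet.} Put $x=\pi(t_k)$ and $y=\pi(t_{k+1})$. By optimality,
$$f_{t_k}(x)+\cL(x,t_k;y,t_{k+1})\ge f_{t_k}(y)+\cL(y,t_k;y,t_{k+1}).$$
On the regular event this implies $|x-y|\le Cu^{2/3-2\delta}$. The sequence $i_k=\lfloor\pi(t_k)/\rho\rfloor$, $0\le k\le m$, therefore takes at most $Cu^{-2}(u^{-e/3-2\delta})^m$ values.

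Fix such a sequence. If $\pi,\pi'$ are disjoint and are within $\rho$ of each other at all the times $t_k$, then each of the $m$ strips $[t_k,t_{k+1}]$ contains two disjoint geodesics joining prescribed intervals of length $3\rho$. The strips are independent. By (F1) and (F5), this has probability at most $C(u^{5e/12})^m$. The union bound is
$$Cu^{-2}\big(u^{e/12-2\delta}\big)^m\le Cu^{-2+me/16}\le Cu.$$
With \eqref{close}, the lemma is proved.
\end{proof}

\begin{proposition}\label{hit}
The passage time $\cL(0,0;0,1)$ is not $\cF_{E^c}$-measurable.
\end{proposition}

\begin{proof}
Otherwise, by shear invariance, all the variables $\cL(x,0;0,1)$ would be $\cF_{E^c}$-measurable, and so would $H(B)$. It suffices to prove that $\mu_H(S\cap E\ne\emptyset)>0$.

Fix one interval of $E_{n_0}$, where $n_0$ is large. For $n\gg n_0$, put $\varepsilon=2^{-3n/2}$, which is smaller than $\lambda^n/3$. In each of the $2^{n-n_0}$ intervals of $E_n$ that it contains, keep the leftmost subinterval of length $\varepsilon$. For such a subinterval $I$, let $A$ be the union of those lying to its right. By \eqref{res},
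$$2\mu_H(S\cap I\ne\emptyset,\ S\cap A=\emptyset)=\EE[QQ'],$$
where $Q=H-H^I$ and $Q'=H^A-H^{I\cup A}$.

We split $A$ into shells, according to whether the distance of an interval from $I$ lies in $[u,2u)$, with $u$ dyadic. Only the values $c\lambda^n\le u\le\lambda^{n_0}$ occur. A shell contains at most $C2^nu^d$ intervals, and $\varepsilon^{2/3}=2^{-n}\le Cu^d$. We resample the shells one after another. Each intermediate field is a directed landscape, so Lemma \ref{add} applies at each step. Hence
$$\PP(Q\ne Q')\le\sum_uCu^c\le C\lambda^{cn_0}.$$

The variables $Q$ and $Q'$ have the same law. By Lemma \ref{infl}, for $n_0$ large,
$$\EE[QQ']\ge\EE[Q^2]-2\|Q\|_4^2\,\PP(Q\ne Q')^{1/2}\ge c\varepsilon^{2/3}=c2^{-n}.$$
The events $\{S\cap I\ne\emptyset,\ S\cap A=\emptyset\}$ are disjoint as $I$ varies. Summing, we get $\mu_H(S\cap E_n\ne\emptyset)\ge c2^{-n_0}$. Since $S$ is compact, we can let $n\to\infty$.
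\end{proof}

\subsection{A lower bound for covariances}\label{spike}
\leavevmode\par
\vspace{0.2cm}

Put $\Gamma(U,V)=\EE[\Cov(U,V|\cF_{E^c})]$. This bilinear form satisfies $|\Gamma(U,V)|\le\|U\|_2\|V\|_2$. By Lemma \ref{fkg}, it is nonnegative on increasing variables. We return to deterministic profiles, as in Section \ref{strip}.

\begin{lemma}\label{lower}
For every $K$ there is $c_K>0$ with the following property. If some integer is $K$-good for both $(f,g)$ and $(f',g')$, then $\Gamma(W,W')\ge c_K$.
\end{lemma}

\begin{proof}
We may assume that this integer is $0$ and that the four profiles vanish at $0$. We will create high peaks near $0$ in two thin strips $[0,\tau]$ and $[1-\tau,1]$.

\emph{Step 1: the peaks.} Let $M\ge1$ and $\eta\in(0,1)$. Let $\mathcal P_-$ be the event that $\cL(0,0;0,\tau)\ge M$ and
\begin{equation}\label{flat}
\cL(x_0,0;x,\tau)\le\log^2(2+|x_0|+|x|)-\tfrac12(x-x_0)^2\quad\text{for all }x_0\text{ and }|x|\ge\eta.
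\end{equation}
We claim that $\PP(\mathcal P_-)>0$ for small $\tau$.

By (F2) and scaling, there is an event $\mathcal R$, with $\PP(\mathcal R^c)\le Ce^{-c\tau^{-3/2}}$, on which
$$\Big|\cL(x,s;y,t)+\frac{(x-y)^2}{t-s}\Big|\le\tau^{-2/3}\log^2\big(2+\tau^{-2/3}(|x|+|y|)\big),\qquad0\le s<t\le\tau.$$
Let $\tau$ be small. On $\mathcal R$, a path from $(0,0)$ to $(0,\tau)$ which leaves $(-\eta/3,\eta/3)$ has negative length. Also on $\mathcal R$, a path which meets $[-\eta/2,\eta/2]$ and ends at a point $x$ with $|x|\ge\eta$ has length at most $-(x-x_0)^2/2$, where $x_0$ is its starting point.

Consider the following two events. The first is that some path from $(0,0)$ to $(0,\tau)$ inside $(-\eta/3,\eta/3)$ has length at least $M$. By (F1), its probability is at least $e^{-CM^{3/2}\tau^{-1/2}}-\PP(\mathcal R^c)$. The second is that \eqref{flat} holds for the paths avoiding $[-\eta/2,\eta/2]$. By (F2), its probability is at least $1/2$. They are independent by (F6), and on $\mathcal R$ they imply $\mathcal P_-$. Thus
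$$\PP(\mathcal P_-)\ge\tfrac12e^{-CM^{3/2}\tau^{-1/2}}-2\PP(\mathcal R^c)>0$$
for small $\tau$. Define $\mathcal P_+$ in the strip $[1-\tau,1]$ by time reversal, and put $\mathcal P=\mathcal P_-\cap\mathcal P_+$.

\emph{Step 2: the effect of the peaks.} Let $\tilde f$ and $\tilde g$ be the profiles obtained by evolving $f$ and $g$ across the two thin strips. Let $M_-$ and $M_+$ be their maxima on $[-\eta,\eta]$. On $\mathcal P$ we have $M_\pm\ge M$. Moreover
$$W=\sup_{x,y}\{\tilde f(x)+\cL(x,\tau;y,1-\tau)+\tilde g(y)\}.$$
Suppose that $\mathcal P$ holds and that the middle strip satisfies (F2) with $\zeta\le\zeta_0$. Below, $C'$ depends only on $K$ and $\zeta_0$.
\begin{itemize}
\item The supremum over $|x|,|y|\le\eta$ is at least $M_-+M_+-C'$.
\item The supremum over $|x|>\eta$, $|y|\le\eta$ is at most $M_++C'$. Indeed, $O_0\le K$ and \eqref{flat} give $\tilde f(x)\le C'(1+|x|)$. The symmetric case is the same.
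\item The supremum over $|x|,|y|>\eta$ is at most $C'$. Indeed, let $x_0,y_0$ be the endpoints of the path, and put $q=(x_0-x)^2+(x-y)^2+(y-y_0)^2\ge(x_0-y_0)^2/3$. By \eqref{env} and \eqref{flat}, the weight is at most $K-|x_0|^{1/10}-q/5+C'\log^2(2+|x_0|+q)$.
\end{itemize}
If $M>2C'$, only the first case matters. With $Y_\tau=\cL(0,\tau;0,1-\tau)$, we then have
\begin{equation}\label{approx}
|W-M_--M_+-Y_\tau|\le\sup_{|x|,|y|\le\eta}|\cL(x,\tau;y,1-\tau)-Y_\tau|.
\end{equation}

\emph{Step 3: conclusion.} By Proposition \ref{hit}, there is a truncation $\phi(z)=(z\wedge n)\vee(-n)$ such that $\gamma=\Gamma(\phi(Y_0),\phi(Y_0))>0$. Fix a realization of the thin strips in $\mathcal P$, and put
$$U=\phi(W-M_--M_+),\qquad U'=\phi(W'-M'_--M'_+).$$
We choose $\zeta_0$ large and $\eta$ small, then $M$ large, and finally $\tau$ small. By \eqref{approx} and the continuity of $\cL$, we can make $U$, $U'$ and $\phi(Y_0)$ as close to $\phi(Y_\tau)$ in $L^2$ as we wish. Hence $\Gamma(U,U')\ge\gamma/2$, and the parameters depend only on $K$ and $d$.

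The variables $U$, $U'$, $W-U$ and $W'-U'$ are increasing functions of the middle strip, and the thin strips are $\cF_{E^c}$-measurable. Lemma \ref{fkg} now gives $\Gamma(W,W')\ge\PP(\mathcal P)\gamma/2$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{end}
\leavevmode\par
\vspace{0.2cm}

For an interval $I=[t,t+r]$, write $E_I=t+rE$.

\begin{proposition}\label{dense}
Let $Z$ be a countable union of compact sets, of Lebesgue measure zero. Suppose that, along a sequence of uniform partitions of $[0,1]$ with mesh $r\to0$, the set $Z$ contains $E_I$ for every interval $I$ of the partition. Then $\mu_H(S\ne\emptyset,\ S\cap Z=\emptyset)=0$.
\end{proposition}

\begin{proof}
Fix $\kappa>0$ and an interval $I=[t,t+r]\subset[0,1-\kappa]$ of one of the partitions. Define
\begin{align*}
p_I&=\mu_H(\max S\in I,\ S\cap Z\cap[0,t]=\emptyset),\\
q_I&=\mu_H(\max S\in I,\ S\cap Z\cap[0,t]=\emptyset,\ S\cap E_I\ne\emptyset).
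\end{align*}
Put $\cH=\sigma(B)\vee(\cG_Z\cap\cF_{0,t})$ and $V=\EE[H|\cH\vee\cF_I]$. By the definition of the spectral measure,
$$p_I=\EE[\Var(V|\cH)],\qquad q_I=\EE[\Var(V|\cH\vee\cF_{(t,t+r)\setminus E_I})].$$

We use the notation \eqref{scale}. Let $f,f'$ be two copies of the past profile which are conditionally independent given $\cH$. Let $g,g'$ be independent copies of the future profile, independent of $(\cH,f,f')$. The variable $V$ is the average of $r^{1/3}W(f,g)$ over $f$ and $g$, given $\cH$. Therefore
\begin{equation}\label{pq}
p_I=r^{2/3}\EE[\Cov(W,W')],\qquad q_I=r^{2/3}\EE[\Gamma(W,W')],
\end{equation}
where $\Cov$ and $\Gamma$ are taken over the rescaled strip, with the four profiles fixed.

We have $\EE[w_jw'_{j'}]=\EE\big[\EE[w_j|\cH]\,\EE[w_{j'}|\cH]\big]$. So Lemma \ref{cov}(ii) and the Cauchy--Schwarz inequality give
\begin{equation}\label{pI}
p_I\le Cr^{2/3}\sum_j\|\EE[w_j|\cH]\|_2^2.
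\end{equation}
Note that $\|\EE[Y|\cH]\|_2\le\|Y\|_*$ for every function $Y$ of $(f,g)$.

The same computation applies with $\sigma(B)\vee\cF_{0,t}$ in place of $\cH$. With Lemma \ref{brown}(ii), it shows that $\mu_H(\max S\in I)\le Cr^{2/3}T^{-1/2}\le Cr$. The law of $\max S$ is thus absolutely continuous on $[0,1-\kappa)$, for every $\kappa$. In particular $\mu_H(\max S\in Z)=0$.

A set $S$ which is counted in $\sum_Iq_I$ meets $Z$, but only within distance $r$ of $\max S$. If $\max S\notin Z$, this cannot happen for arbitrarily small $r$. By dominated convergence,
\begin{equation}\label{qzero}
\sum_Iq_I\longrightarrow0\qquad\text{as }r\to0.
\end{equation}

We now compare $p_I$ with $q_I$. Let $\mathcal B_j$ be the event that $j$ is $K$-good for both $(f,g)$ and $(f',g')$. When $j$ is $K$-good, $w_j\le K^8$. By \eqref{pI} and Lemma \ref{brown}(iii), for $r$ small enough depending on $K$,
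$$p_I\le CK^{16}r^{2/3}\sum_j\PP(\mathcal B_j)+\epsilon_Kr,$$
where $\epsilon_K\to0$ as $K\to\infty$. At most $K^{10}+1$ of the events $\mathcal B_j$ can occur simultaneously. So \eqref{pq}, Lemma \ref{lower} and the nonnegativity of $\Gamma$ give
$$q_I\ge\frac{c_K}{K^{10}+1}\,r^{2/3}\sum_j\PP(\mathcal B_j).$$
It follows that $p_I\le C_Kq_I+\epsilon_Kr$. We sum over $I$ and obtain, for $r<\kappa$,
$$\mu_H(S\ne\emptyset,\ S\cap Z=\emptyset,\ \max S\le1-2\kappa)\le\sum_Ip_I\le C_K\sum_Iq_I+\epsilon_K.$$
Let $r\to0$ and use \eqref{qzero}. Then let $K\to\infty$ and $\kappa\to0$.
\end{proof}

Let $\mathcal D$ be the class of functionals $\Phi(W_1,\dots,W_k)$, where $\Phi$ is bounded and Lipschitz, and $W_i=\cL(x_i,s_i;y_i,t_i)$ with dyadic $s_i<t_i$. This class is dense in $L^2$. So it is enough to prove the theorem on $\mathcal D$.

\begin{proof}[Proof of Theorem \ref{main}(i)]
Take independent Brownian motions $B_1,\dots,B_k$, and put
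$$H_i=\sup_x\{B_i(x-x_i)+\cL(x,s_i;y_i,t_i)\},\qquad\tilde U=\Phi(H_1,\dots,H_k).$$
Let $I$ be an interval of small length $r$, at distance at least $\kappa$ from all the times $s_i,t_i$. By \eqref{res} and Lemma \ref{infl},
\begin{equation}\label{first}
\mu_{\tilde U}(S\cap I\ne\emptyset)\le C_\kappa r^{2/3}.
\end{equation}
Almost every $S$ lies in $[\min_is_i,\max_it_i]$, at a positive distance from these times. Let $N_r(S)$ be the number of intervals $[nr,(n+1)r]$, $n\in\ZZ$, which meet $S$. By \eqref{first} and Fatou's lemma, $\liminf_{r\to0}r^{1/3}N_r(S)<\infty$ for almost every $S$.

Thus (i) holds for $\tilde U$, for almost every value of $(B_i)$. Choosing the $B_i$ in the events \eqref{peak}, we approximate $\Phi(W_1,\dots,W_k)$ in $L^2$. Since the functionals satisfying (i) form a closed subspace, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Let $Z$ be the union of the sets $E_I$ over all dyadic intervals $I\subset\RR$. By Proposition \ref{dense} and \eqref{peak}, $\EE[\cL(0,0;0,1)|\cG_Z]$ is constant. By (F1) and the same proposition, this remains true for every passage time with dyadic $s<t$.

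Let $U=\Phi(W_1,\dots,W_k)\in\mathcal D$, and put $\Sigma=\ell\sum_iW_i$, where $\ell$ is the Lipschitz constant of $\Phi$. Both $\Sigma+U$ and $\Sigma-U$ are increasing. Lemma \ref{fkg} gives
$$\Var(\EE[U|\cG_Z])\le\Var(\EE[\Sigma|\cG_Z])=0.$$
So $\cG_Z$ is trivial. In other words, for every $U\in L^2$, $\mu_U$-almost every nonempty $S$ meets $Z$.

By stationarity, the same holds with $Z+z$ in place of $Z$, for every $z\in\RR$. Fubini's theorem shows that the difference set $S-Z$ has full Lebesgue measure for almost every nonempty $S$. For some $I$, the set $S-E_I$ then has positive measure. It is a Lipschitz image of $S\times E$, and $E$ has box dimension $d$. Hence
$$1\le\dim_H(S\times E)\le\dim_HS+d.$$
Letting $d$ decrease to $2/3$ along a sequence, we get $\dim_HS\ge1/3$. The reverse inequality follows from (i).
\end{proof}

\section{Interpretation using resampling}\label{interp}

Theorem \ref{main} determines the exponent at which the landscape becomes noise sensitive. Let $\cL^{(r)}$ be obtained from $\cL$ by resampling each strip $[nr,(n+1)r]$ independently with probability $p_r$.

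\begin{proposition}
As $r\to0$, the following hold for every square integrable functional $U$.
\begin{itemize}
\item[(i)] If $p_rr^{-1/3}\to0$, then $U(\cL^{(r)})\to U(\cL)$ in $L^2$.
\item[(ii)] If $p_r\ge r^{1/3-\eta}$ for some $\eta>0$, then $\Cov(U(\cL),U(\cL^{(r)}))\to0$. Consequently $(\cL,\cL^{(r)})$ converges in law to a pair of independent landscapes.
\end{itemize}
\end{proposition}

\begin{proof}
By \eqref{res},
$$\EE[U(\cL)U(\cL^{(r)})]=\int(1-p_r)^{N_r(S)}\,\mu_U(dS).$$
For the functionals $\tilde U$ of Section \ref{end}, the family $r^{1/3}N_r(S)$ is tight by \eqref{first}. This gives (i) for $\tilde U$, and also conditionally on the events \eqref{peak}. The general case follows by approximation in $L^2$.

The lower box dimension of a set is at least its Hausdorff dimension. By Theorem \ref{main}(ii), almost every nonempty $S$ therefore satisfies $N_r(S)\ge r^{-1/3+\eta/2}$ for small $r$. Dominated convergence gives the first assertion of (ii), and polarization gives the second.
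\end{proof}

The exponent is the same as in the threshold $n^{-1/3}$ of \cite{GH}, a strip of height $r=1/n$ playing the role of one line of the prelimiting model.

\vspace{0.3cm}
\noindent\textbf{Final remarks and open problems.}\\
Our argument leaves the following questions unanswered.
\begin{itemize}
\item What is the exact Hausdorff gauge of the spectral sets? Does $r^{1/3}N_r(S)$ converge to a positive limit?
\item The spectral set of a particle of the Brownian web is a Brownian zero set. Is there a comparable description for $\cL(0,0;0,1)$?
\item What is the dimension of the planar spectral sets of the two-dimensional noise of \cite{GGH}?
\end{itemize}

\end{document}
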